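\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{Thm}{Main Theorem}
\newtheorem*{ZThm}{Corollary (Zariski's theorem)}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\PP}{\mathbb P}
\newcommand{\CO}{\mathcal O}
\newcommand{\CF}{\mathcal F}
\newcommand{\CI}{\mathcal I}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\Der}{\mathrm{Der}}

\title{On Zariski's theorem for arbitrary surfaces in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Zariski's characterization of nodal curves to all smooth projective surfaces in any characteristic $p$. Consider a family of integral curves of large degree and of at least the expected dimension, whose geometric genus $g$ is at least a fixed fraction of the arithmetic genus $g+\delta$. We prove that its general member is nodal, unless the family comes from one of finitely many separable covers of the surface, or $p>0$ and $\delta\ge \max\{\frac{p-1}{500},p-c_0\}\,g$. Here $c_0$ is an absolute constant. Inseparable isogenies give counterexamples with $\delta=(p-1)(g-1)$, so the threshold is sharp up to the value of $c_0$.
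\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $S$ be a smooth connected projective surface over an algebraically closed field $k$ of characteristic $p\ge0$, and $H$ a very ample divisor on $S$. The {\em Severi variety} $V^\irr_{g,d}\subseteq|dH|$ is the locus of integral curves of geometric genus $g$. We write $p_a$ for the arithmetic genus of the members of $|dH|$, and set $\delta:=p_a-g$. The {\em expected dimension} of the Severi variety is $\dim|dH|-\delta$. This paper is concerned with the question of when its components have the expected dimension and generically parameterize nodal curves.

For the plane in characteristic zero, this is always so. That is a theorem of Zariski \cite{Zar82}, see also Arbarello and Cornalba \cite{AC81}, and it underlies Harris' solution of the Severi problem \cite{Har86}. It was extended to many rational surfaces \cite{Har86,KS13}. Dedieu and Sernesi \cite{DS17} raised the question for all complex surfaces, and obtained partial answers when the canonical class is numerically trivial. For complex surfaces of general type, Chiantini and Sernesi \cite{CS97} and Greuel, Lossen and Shustin \cite{GLS97} used Bogomolov instability to show that families of curves with few enough singularities have the expected dimension; see also Nishinou \cite{Nis23}.

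In positive characteristic, neither of these methods applies as it stands. Bogomolov's inequality may fail. Moreover, a simultaneous normalization of a family of curves may exist only after an inseparable base change, and then first order deformations of the curves no longer bound the dimension in the usual way. In 2013, Tyomkin \cite{Tyo13} showed that the nodality assertion is in fact false on some weighted projective planes. Christ, He and Tyomkin proved it for the plane \cite{CHT23}, and for certain other toric surfaces \cite{CHT22}. Their proofs degenerate the curves by tropical methods, and rely on the toric structure.

\subsection{The main result}
For an integral curve $C\subset S$, let $f\colon X\to S$ be its normalization, and $D$ the {\em ramification divisor}, i.e., the divisor of zeros of $df$. Thus, $\deg D$ counts the cusps of $C$ with multiplicities. Following \cite{CHT23}, we call an irreducible family $V\subseteq V^\irr_{g,d}$ {\em generically equinormalizable} if the normalization of its generic member over $k(V)$ is smooth.

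\begin{Thm}
There is an absolute constant $c_0$ with the following property. Given $S$, $H$ and $\varepsilon>0$, there exist numbers $d_0$ and $c$, and finitely many finite separable covers $Y_i\to S$ of degrees $m_i\ge 2$ by normal integral surfaces, such that the following holds. Let $d\ge d_0$ and $g\ge\varepsilon d^2$. Let $V\subseteq V^\irr_{g,d}$ be an irreducible subvariety with $\dim V\ge\dim|dH|-\delta$, and $C$ a general member of $V$. Then at least one of the following is true.
\begin{enumerate}
\item The curve $C$ is nodal, its nodes impose independent conditions on $|dH|$, and $\dim V=\dim|dH|-\delta$.
\item The map $f$ factors through some $Y_i$. Furthermore, $\deg D\le c$, $\dim V\le \dim|dH|-\delta+c$, and
$$\delta\ge(m_i-1)g-cd.$$
\item We have $p>0$, the family $V$ is not generically equinormalizable, $\deg D>g/100$, and
$$\delta\ge\max\Big\{\frac{p-1}{500},\,p-c_0\Big\}\cdot g.$$
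\end{enumerate}
\end{Thm}

No assumption is made on the surface. It may be of general type, supersingular, or not liftable to characteristic zero, and its Picard scheme may be non-reduced.

Both exceptional cases occur. \'Etale covers of degree $m$ give families of excess dimension with $\delta=(m-1)g+O(d)$ (Example~\ref{ex:etale}). Inseparable isogenies of abelian surfaces give non-nodal families of the expected dimension with $\delta=(p-1)(g-1)$ (Example~\ref{ex:insep}). So, for families that do not come from a separable cover, the theorem locates the onset of the characteristic $p$ pathology at $\delta/g=p$, up to an absolute additive constant.

When $\delta/g$ is small, both exceptions disappear.

\begin{ZThm}
Let $0<\theta<1$, and if $p>0$, assume also that $\theta<\frac{p-1}{500}$. Then for all large $d$ and all $g$ such that $\delta\le\theta g$, every irreducible component of $V^\irr_{g,d}$ has dimension $\dim|dH|-\delta$, and its general member is nodal.
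\end{ZThm}

In particular, on any surface and in any characteristic, an integral curve in $|dH|$ with $d\gg0$ and $\delta\le g/600$ is a limit of nodal curves of the same geometric genus.

\subsection{The techniques and the idea of the proof}
We use no degenerations. The basic tool is Castelnuovo's bound, read as an estimate on the number of sections: a divisor of degree $a$ on $X$ has at most $4(a+dH^2)^2/g$ of them. On one hand, the cusps impose at least $\frac12\deg D$ conditions on the map $f$. On the other hand, the failure of these conditions to be independent is measured by $h^0(X,K_S+3D)$, which is of order at most $(d+\deg D)^2/g$. Comparing the two yields a gap: either $\deg D$ is bounded, or $\deg D>g/100$.

In the first case, the remaining obstructions vanish unless a bounded multiple of $H$ has a section on $X$ that does not come from $S$. Such a section satisfies an algebraic equation of bounded degree, so $X$ lies on a cover of $S$ that belongs to a bounded family. This is the classical idea that a curve of large genus lies on a surface of small degree; see \cite{Har82}. We show that the cover is separable and that its ramification locus is negative definite, and then prove that such covers do not deform. The resulting bound on the degree of the cover is an analogue of Nori's bound \cite{Nor83}; see also \cite{BC22}.

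In the second case, many tangent vectors to the space of maps move the cusps along the curve and fix its image to first order. They define a foliation. Its canonical bundle formula, in the form used by Patakfalvi and Waldron \cite{PW22} to generalize Tate's genus change theorem \cite{Tat52}, shows that each such vector contributes at least $\frac{p-1}{2}$ to $\delta$. Genus change was applied in a related way to rational curves by Ito, Ito and Liedtke \cite{IIL20}. To reach the threshold $p-c_0$, we apply Castelnuovo's bound a second time, now to the regular but non-smooth generic curve, whose genus is at least $pg/500$. This shows that the curves solve a first order differential equation with few coefficients. Linearizing the equation, we find that most of the characteristic series of the family factors through Frobenius.

\subsection{Limitations and open questions}
The Main Theorem does not solve the Severi problem on an arbitrary surface. It describes the general members of the components, but does not count the components. I expect that, for $g\ge\varepsilon d^2$ and $d\gg0$, only one component fails to come from a cover of $S$, but I cannot prove this. The families in case (3) are not classified either. It is natural to ask whether they all come from inseparable covers. No attempt has been made to optimize the numerical constants.

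\subsection{The structure of the paper}
In Section~\ref{sec:severi}, we fix the notation and bound the dimension of a family in terms of its singularities. Section~\ref{sec:series} contains the estimate on linear series and the gap for the number of cusps. The two sides of the gap are treated in Sections~\ref{sec:few} and~\ref{sec:many}. In Section~\ref{sec:proof}, we deduce the Main Theorem and its corollary, and give the examples.

\section{Severi varieties}\label{sec:severi}
In this section, we prove a lower and an upper bound on the dimension of a family of curves of given genus. Throughout the paper, we fix $S$, $H$ and $\varepsilon$, set $h:=H^2$ and $L:=dH$, and assume that $g\ge\varepsilon d^2$ and that $d$ is large. The meaning of ``large'', and all constants implied by the symbol $O(\cdot)$, depend only on $S,H,\varepsilon$. We use the same notation for a divisor on $S$ and for its pullback to a curve.

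\begin{prop}\label{prop:lower}
Every irreducible component of $V^\irr_{g,d}$ has dimension at least $\dim|L|-\delta$.
\end{prop}

\begin{proof}
Let $z$ be a singular point of an integral curve $C\in|L|$, and $\delta_z$ its $\delta$-invariant. Let $B_z$ be the smooth base of its miniversal deformation, and $B_z^\delta\subseteq B_z$ the $\delta$-constant locus. Choose an integral plane curve of large degree whose only singularity is formally isomorphic to $(C,z)$. Its linear system maps smoothly to $B_z$, \'etale locally, and the preimage of $B^\delta_z$ is the germ of a plane Severi variety. By \cite[Proposition~2.7]{CHT23}, plane Severi varieties are equidimensional of the expected dimension. Hence $B^\delta_z$ has pure codimension $\delta_z$. The germ of $V^\irr_{g,d}$ at $[C]$ is the preimage of $\prod B^\delta_z$ under a morphism to the smooth variety $\prod B_z$, and the assertion follows.
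\end{proof}

Let $\CM$ be the moduli space of maps $f\colon X\to S$ from smooth connected projective curves of genus $g$ that are birational onto their images. It is an algebraic space, and its tangent space at $f$ is $H^0(X,\CN_f)$, where $\CN_f:=f^*T_S/T_X$. The wedge product with $df$ identifies the quotient of $\CN_f$ by its torsion with
$$\CN'_f:=\omega_X(-K_S-D).$$
If $C=f(X)\in|L|$, then the Riemann--Roch theorem gives
\begin{equation}\label{eq:chi}
\chi(\CN_f)=g-1-K_S\cdot L,\qquad \dim|L|-\delta=\chi(\CN_f)+\chi(\CO_S)-1=g+O(d).
\end{equation}

The Fitting ideal of $f_*\CO_X$ defines a morphism from $\CM$ to the scheme of effective divisors on $S$. Its differential is induced by
\begin{equation}\label{eq:diff}
f_*\CN_f\to f_*\CN'_f\subseteq f_*\omega_X(-K_S)\subseteq\omega_C(-K_S)=\CO_C(L),
\end{equation}
as one checks on the smooth locus of $C$. For an effective divisor $E$ on $X$, we define an ideal sheaf $\CI_E\subseteq\CO_S$ of finite colength by letting $\CI_E(L)$ be the preimage of $f_*\omega_X(-K_S-E)\subseteq\CO_C(L)$. Thus, there is an exact sequence
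\begin{equation}\label{eq:adj}
0\to\CO_S\to\CI_E(L)\to f_*\omega_X(-K_S-E)\to0 .
\end{equation}
If $C$ is nodal, then $\CI_0$ is the ideal sheaf of the nodes.

\begin{prop}\label{prop:upper}
Let $V\subseteq V^\irr_{g,d}$ be irreducible, and $C$ a general member. Define a number $w$ and a divisor $E$ on $X$ in one of the following ways:
\begin{itemize}
\item[(a)] $w:=\frac12\deg D$ and $E:=2D$;
\item[(b)] if $D=0$, and distinct points $x_1,x_2,x_3$ have the same image, $w:=1$ and $E:=2\sum x_i$;
\item[(c)] if $D=0$, and distinct points $x_1,x_2$ have the same image and the same tangent line, $w:=1$ and $E:=2\sum x_i$.
\end{itemize}
Then,
\begin{enumerate}
\item $\dim V\le\chi(\CN_f)-w+h^0(X,K_S+D+E)$, and
\item if $H^1(S,\CI_{D+E}(L))=0$, then $\dim V\le\dim|L|-\delta-w$.
\end{enumerate}
\end{prop}

\begin{proof}
In case (a), write $D=\sum r_ix_i$. In each case, let $r$ be the number of the points $x_i$. In the moduli space of maps with $r$ distinct marked points, consider the subspace $W$ defined by the condition that (a) $df$ vanishes on $\sum r_ix_i$, or (b) $f(x_1)=f(x_2)=f(x_3)$, or (c) $f(x_1)=f(x_2)$ and $df(x_1)\wedge df(x_2)=0$. Let $W_L$ be the fiber of $W\to\mathrm{Pic}(S)$ over $L$. A subvariety of $W_L$ dominates $V$, so it is enough to bound the tangent space of $W_L$.

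First order deformations of the pointed map are the global sections of $\CN:=f^*T_S/T_X(-\sum x_i)$, and $\chi(\CN)=\chi(\CN_f)+r$. Near the marked points, represent such a section by a section $\xi$ of $f^*T_S$, written in local coordinates on $S$. Then the tangent space to $W$ is given by $\ell$ independent linear equations on the jets of $\xi$, as follows.

In case (a), if $\xi=\sum\xi_jt^j$ near $x_i$, with $\xi_j\in k^2$, the equations are $j\xi_j=0$ for $1\le j\le r_i$. At least $\lceil r_i/2\rceil$ of these $j$ are non-zero in $k$, and $2\lceil r_i/2\rceil-1\ge r_i/2$. In case (b), the equations are $\xi(x_1)=\xi(x_2)=\xi(x_3)$, so $\ell=4$. In case (c), they are $\xi(x_1)=\xi(x_2)$ and $\xi'(x_1)\wedge f'(x_2)+f'(x_1)\wedge\xi'(x_2)=0$, so $\ell=3$. In all cases, $\ell-r\ge w$.

The equations vanish on $T_X(-\sum x_i)$ and on $f^*T_S(-E)$. Let $\CN_0\subseteq\CN$ be the image of the latter sheaf. Then the tangent space $TW$ is the preimage in $H^0(\CN)$ of a subspace of codimension $\ell$ in $H^0(\CN/\CN_0)$. Therefore $H^0(\CN_0)\subseteq TW$, and
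$$\dim TW\le h^0(\CN_0)+h^0(\CN/\CN_0)-\ell=\chi(\CN)-\ell+h^1(\CN_0)\le\chi(\CN_f)-w+h^1(\CN_0).$$
The quotient of $\CN_0$ by its torsion is $\omega_X(-K_S-D-E)$. Hence $h^1(\CN_0)=h^0(X,K_S+D+E)$, which proves (1).

Under the assumption of (2), the sequence \eqref{eq:adj} for $D+E$ shows that $h^1(\CN_0)\le h^2(\CO_S)$, and that $H^0(\CN_0)$ surjects onto $H^1(\CO_S)$. By \eqref{eq:diff}, this surjection is the restriction of the differential of $W\to\mathrm{Pic}(S)$. Thus, $\dim TW_L\le\chi(\CN_f)-w+h^2(\CO_S)-h^1(\CO_S)$, and (2) follows from \eqref{eq:chi}.
\end{proof}

\section{Linear series on curves of large genus}\label{sec:series}
The goal of this section is the following dichotomy.

\begin{prop}\label{prop:gap}
Let $V\subseteq V^\irr_{g,d}$ be irreducible with $\dim V\ge\dim|L|-\delta$. If $\deg D\le g/100$ for a general member, then $\deg D=O(1)$ and $\dim V=\dim|L|-\delta+O(1)$.
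\end{prop}

We need a weak form of Castelnuovo's bound for singular curves in arbitrary characteristic. Since the general position lemma fails for some strange curves, we include a proof. The use of a partition into independent sets to bound regularity is borrowed from \cite{NT20}.

\begin{lem}\label{lem:cast}
Let $\Gamma$ be an integral projective curve of arithmetic genus $\gamma>0$ over an algebraically closed field. If $\Gamma$ admits a birational morphism onto a non-degenerate curve of degree $a$ in $\PP^r$, then $r\le 4a^2/\gamma$.
\end{lem}

\begin{proof}
Passing to the image does not decrease $\gamma$, so we may assume that $\Gamma\subset\PP^r$. The geometric generic hyperplane section $Z$ consists of $a$ distinct points, and contains an independent subset $B$ of cardinality $r$. The incidence variety of points of $\Gamma$ and hyperplanes is irreducible. Hence the Galois group acts transitively on $Z$, and it preserves linear independence. Averaging $|Z'\cap\sigma B|\le\mathrm{rank}(Z')$ over the permutations $\sigma$ so obtained, we get $|Z'|\le\frac ar\,\mathrm{rank}(Z')$ for all $Z'\subseteq Z$.

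By Edmonds' theorem \cite{Edm65}, a finite set of vectors is a union of $t$ independent sets provided $|Z'|\le t\cdot\mathrm{rank}(Z')$ for all subsets $Z'$. Thus, $Z$ is a union of $t:=\lceil a/r\rceil\le 2a/r$ independent sets.

Let $z\in Z$, and let $I\not\ni z$ be a non-empty independent set. There is $y\in I$ such that $z$ is not in the span of $I\setminus\{y\}$. So $I$ lies on a union of two hyperplanes that misses $z$. It follows that the Hilbert function of $Z$ satisfies $h_Z(j)=a$ for $j\ge 2t$. Summing the inequalities $h^0(\CO_\Gamma(j))-h^0(\CO_\Gamma(j-1))\ge h_Z(j)$, and applying the Riemann--Roch theorem, we obtain
$$\gamma\le\sum_{j\ge1}\big(a-h_Z(j)\big)\le 2ta\le 4a^2/r.\qedhere$$
\end{proof}

\begin{cor}\label{cor:cast}
Let $X$ be the normalization of a member of $V^\irr_{g,d}$. For any divisor $A$ on $X$,
$$h^0(X,A)\le 4(\deg A+dh)^2/g.$$
In particular, if $\deg A=O(d)$, then $h^0(X,A)=O(1)$.
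\end{cor}

\begin{proof}
If $h^0(A)>0$, then the moving part of $|A+H|$ defines a birational morphism onto a curve of degree at most $\deg A+dh$ in $\PP^r$, where $r\ge h^0(A)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
By \eqref{eq:chi} and Proposition~\ref{prop:upper}~(1) in case (a),
\begin{equation}\label{eq:excess}
0\le\dim V-(\dim|L|-\delta)\le h^0(X,K_S+3D)-\tfrac12\deg D+O(1).
\end{equation}
Using Corollary~\ref{cor:cast} and the inequality $(3u+v)^2\le10u^2+10v^2$, we get
$$\deg D\le\frac{8\,(3\deg D+O(d))^2}{g}+O(1)\le\frac{80(\deg D)^2}{g}+O(1)\le\frac45\deg D+O(1).$$
Hence $\deg D=O(1)$. The second assertion now follows from \eqref{eq:excess} and Corollary~\ref{cor:cast}.
\end{proof}

\section{Families with few cusps}\label{sec:few}
In this section, we construct the covers $Y_i$ and prove the following.

\begin{thm}\label{thm:few}
Let $V\subseteq V^\irr_{g,d}$ be irreducible with $\dim V\ge\dim|L|-\delta$, and assume that $\deg D\le g/100$ for a general member. Then $V$ satisfies assertion (1) or (2) of the Main Theorem, for a finite set of covers that depends only on $S,H,\varepsilon$.
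\end{thm}

The finiteness comes from the next lemma, which is proved at the end of the section.

\begin{lem}\label{lem:rigid}
Let $\CY\to T$ be a smooth projective family of connected surfaces over a smooth irreducible variety, and $\Phi\colon\CY\to S\times T$ a $T$-morphism that is generically finite on each fiber. Suppose that a fiber $Y_0\to S$ is \'etale outside a possibly empty curve $R$ with negative definite intersection matrix. Then all fibers over a dense open subset of $T$ are birational to $Y_0$ over $S$.
\end{lem}

By Proposition~\ref{prop:gap}, there is a positive integer $e=O(1)$ such that $3\deg D+6\le e$. Fix $b>0$ such that $H^1(S,bH)=0$ and $bH-K_S$ is very ample, and set $a:=b+e$. The proof of the theorem splits according to whether or not the map
\begin{equation}\label{eq:res}
H^0(S,aH)\to H^0(X,aH)
\end{equation}
is surjective.

\subsubsection*{Step 1: If \eqref{eq:res} is surjective for a general member, then assertion (1) holds.}
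We claim that $H^1(S,\CI_E(L))=0$ for any effective divisor $E$ on $X$ of degree at most $e$.

Pick $u,u'\in H^0(S,eH)$ without common components whose pullbacks vanish on $E$; products of suitable hyperplane sections will do. Let $\eta\in H^0(X,bH+E)$. Then $\eta u$ and $\eta u'$ are the pullbacks of some $F,F'\in H^0(S,aH)$. The section $Fu'-F'u$ vanishes on $C$, and hence is zero, since $d>a+e$. Thus, $u$ divides $F$, and $\eta$ is the pullback of $F/u$. Therefore $h^0(X,bH+E)=h^0(S,bH)$.

Twist \eqref{eq:adj} by $K_S-bH$. Since $H^1(S,K_S-bH)=0$ and $H^2(S,L+K_S-bH)=0$, we get an exact sequence
$$0\to H^1(\CI_E(L+K_S-bH))\to H^1(X,\omega_X(-bH-E))\to H^2(S,K_S-bH)\to0 .$$
The last two terms have equal dimensions by Serre duality, so the first term vanishes. Let $G\in|bH-K_S|$ be a smooth curve that misses the scheme defined by $\CI_E$. Then $H^1(G,L)=0$ because $d$ is large, and the claim follows from the sequence
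$$0\to\CI_E(L-G)\to\CI_E(L)\to\CO_G(L)\to0.$$

We may now apply Proposition~\ref{prop:upper}~(2). Case (a) gives $D=0$ and $\dim V=\dim|L|-\delta$. Cases (b) and (c) then show that $C$ has neither three branches through a point nor two tangent branches. Thus, $C$ is nodal, and the claim for $E=0$ says that its nodes impose independent conditions.

\smallskip
From now on, we assume that \eqref{eq:res} fails to be surjective for a dense set of members of $V$.

\subsubsection*{Step 2: The construction of a bounded family of covers.}
Let $\eta\in H^0(X,aH)$ be a section that does not come from $S$. Fix an integer $n>72h^2/\varepsilon$, and consider the map
$$\bigoplus_{i=0}^nH^0(S,(2n-i)aH)\to H^0(X,2naH),\qquad (F_i)\mapsto\sum F_i\eta^i.$$
Since $h^0(S,jH)\ge j^2/2$, the source has dimension at least $(n+1)n^2a^2/2$. By Corollary~\ref{cor:cast}, the target has dimension at most $36n^2a^2h^2/\varepsilon$. Thus, the kernel is non-zero.

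Let $P\to S$ be the projective completion of the total space of $\CO_S(aH)$, and $S_\infty\subset P$ the section at infinity. The section $\eta$ lifts $f$ to a map $X\to P\setminus S_\infty$. By the above, its image lies on an integral component $Y'$ of a member of a fixed linear system on $P$. As $d$ is large, $Y'$ is not the preimage of $C$, and so it dominates $S$. It is neither $S_\infty$ nor the graph of an element of $H^0(S,aH)$. The components with these properties form a constructible subset $\mathfrak F$ of a scheme of finite type, which does not depend on $d$.

We resolve the geometric generic members of $\mathfrak F$, spread out, and use Noetherian induction. This gives finitely many smooth projective families $\CY\to T$ over smooth irreducible varieties, with morphisms $\CY\to P$, whose fibers are resolutions of members of $\mathfrak F$, and such that every member of $\mathfrak F$ occurs. At each stage of the induction, we are free to shrink $T$ and to replace it by a finite cover. We may therefore assume the following for the maps $\phi\colon Y\to S$ from the fibers of any one family.
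\begin{itemize}
\item Either all of them are separable, or none is. In the latter case, $\phi^*\Omega_S\to\Omega_Y$ factors through the restriction of a line bundle $\mathcal G$ on $\CY$.
\item In the separable case, the components of the ramification divisor $R\sim K_Y-\phi^*K_S$ are the restrictions of relative divisors on $\CY$, and their multiplicities are constant. If their intersection matrix is negative definite, then all the fibers are birational to each other over $S$. Here we use Lemma~\ref{lem:rigid}.
\item If $\phi$ is birational, then $Y'$ is the graph of a rational section of $aH$ with a pole along an integral curve $\Pi\subset S$. The curve $\Pi$ and the components of $\phi^*\Pi$ are the restrictions of relative divisors, again with constant multiplicities.
\item There is $N$ such that $N\phi^*H\pm A$ is linearly equivalent to an effective divisor, where $A$ is any of $K_Y$, $\mathcal G$, and a fixed relatively ample divisor. This is possible since $\phi^*H$ is big.
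\end{itemize}
The locus over which $Y\to Y'$ is not an isomorphism has bounded degree, so $X$ lifts to $Y$. For any lift of $f$ to $Y$, we have $\phi^*H\cdot X=dh$. Hence the image of $X$ is not a component of any of the effective divisors above, and
\begin{equation}\label{eq:bounded}
A\cdot X=O(d)
\end{equation}
for each $A$ in the last item.

Consider the lifts of members of $V$ to fibers of $\CY\to T$ that avoid the preimage of $S_\infty$. By \eqref{eq:bounded}, they form a constructible set of finite type in the relative moduli space of maps. For one of our families, this set has an irreducible locally closed subset $\mathcal H$ that dominates $V$. We fix this family, and let $X\to Y$ be a general point of $\mathcal H$.

\subsubsection*{Step 3: The map $\phi$ is separable, and $R\cdot X=O(1)$.}
If $\phi$ is inseparable, then the map $f^*\Omega_S\to\omega_X$, whose image is $\omega_X(-D)$, factors through $\mathcal G|_X$. Hence $2g-2-\deg D\le\mathcal G\cdot X=O(d)$, which is impossible. So $\phi$ is separable.

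Let $\CN_Y$ be the normal sheaf of $X\to Y$, and $D_Y\le D$ its ramification divisor. Then
$$\dim V\le\dim\mathcal H\le\dim T+h^0(\CN_Y)=\dim T+g-1-K_Y\cdot X+h^0(X,K_Y+D_Y).$$
The last term is $O(1)$ by \eqref{eq:bounded} and Corollary~\ref{cor:cast}. Since $K_Y\cdot X=K_S\cdot L+R\cdot X$, comparison with \eqref{eq:chi} gives $R\cdot X=O(1)$. Each component of $R$ has non-negative intersection with $X$, so all these intersection numbers are $O(1)$.

\subsubsection*{Step 4: The degree of $\phi$ is at least two, and $R$ is negative definite.}
Suppose that $\phi$ is birational. The strict transform of $\Pi$ is mapped to $S_\infty$, so it does not meet $X$. The other components of $\phi^*\Pi$ are exceptional, and hence are components of $R$. Thus, $d\le L\cdot\Pi=X\cdot\phi^*\Pi=O(1)$, a contradiction.

Suppose next that some non-zero integral combination $Z$ of the components of $R$ has $Z^2\ge0$. Replacing the coefficients by their absolute values, we may assume that $Z$ is effective. The coefficients can be chosen to depend only on the family, so $Z\cdot X=O(1)$. By the Hodge index theorem, $Z\cdot\phi^*H\ge1$. By adjunction and \eqref{eq:bounded}, the class of $X$ on $Y$ satisfies
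\begin{equation}\label{eq:square}
X^2\ge2g-2-K_Y\cdot X=2g+O(d).
\end{equation}
The orthogonal complement of $X$ in the N\'eron--Severi space is negative definite. The Cauchy--Schwarz inequality for the projections of $Z$ and $\phi^*H$ to this complement gives
$$X^2\,(Z\cdot\phi^*H)\le2\,(Z\cdot X)(\phi^*H\cdot X)=O(d),$$
which contradicts \eqref{eq:square}.

\subsubsection*{Step 5: The conclusion.}
Let the $Y_i$ be the normalizations of $S$ in the function fields of the fibers of those families for which $\phi$ is separable of degree at least two, and $R$ is negative definite. By Step~2, each family contributes only one cover. By Steps~3 and~4, a general member of $V$ lifts to some $Y_i$, and $m_i=\deg\phi$. The Hodge index theorem gives
$$X^2\le\frac{(X\cdot\phi^*L)^2}{(\phi^*L)^2}=\frac{L^2}{m_i}.$$
Together with \eqref{eq:square}, this yields $p_a=\frac12L^2+O(d)\ge m_ig+O(d)$. The remaining parts of assertion (2) are contained in Proposition~\ref{prop:gap}. This proves Theorem~\ref{thm:few}.\qed

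\begin{proof}[Proof of Lemma~\ref{lem:rigid}]
Set $U:=Y_0\setminus R$. We first check that $H^0(U,jH)$ is finite dimensional for all $j$. A non-zero element extends to a section of $jH+Z$ on $Y_0$, where $Z$ is its polar divisor, which is supported on $R$. The zero divisor of the extension has no component in common with $Z$, and hence $-Z^2\le jH\cdot Z$. By negative definiteness, only finitely many $Z$ satisfy this inequality, as needed.

We may assume that $T$ is affine. Let $(\Lambda,\mathfrak m)$ be its completed local ring at $0$. The map $\Phi$ is \'etale along $U$, and \'etale schemes lift uniquely to nilpotent thickenings. Thus, the infinitesimal neighborhoods of $U$ in $\CY$ are compatibly isomorphic to $U\times\mathrm{Spec}(\Lambda/\mathfrak m^i)$ over $S\times T$. By the finiteness just proved, passing to the limit gives a homomorphism of graded algebras over $\bigoplus_jH^0(S\times T,jH)$,
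$$\bigoplus_jH^0(\CY,jH)\to\bigoplus_jH^0(U,jH)\otimes_k\Lambda,$$
in which the tensor product is not completed.

The extension $k(\CY)/k(S\times T)$ is separable, and $\Phi_*\CO_\CY(jH)$ is globally generated for large $j$. So the extension has a primitive element $v/u$, with $v\in H^0(\CY,jH)$ and $u\in H^0(S,jH)$. Let $\Omega$ be the fraction field of $\Lambda$. The image of $v/u$ in $\Omega(Y_0)$ is a root of the minimal polynomial of $v/u$. We obtain an embedding $k(\CY)\subseteq\Omega(Y_0)$ over $k(S\times T)$, that is, a dominant rational map $(Y_0)_\Omega\dashrightarrow\CY_\Omega$ over $S_\Omega$. Both surfaces have the same degree over $S_\Omega$, since the self-intersection of the pullback of $H$ is constant in the family. Hence the map is birational. It is defined over a finitely generated $\CO(T)$-subalgebra of $\Omega$, and the lemma follows by specialization.
\end{proof}

\section{Families with many cusps}\label{sec:many}
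We turn to the other side of the gap.

\begin{thm}\label{thm:many}
Let $V\subseteq V^\irr_{g,d}$ be irreducible with $\dim V\ge\dim|L|-\delta$, and assume that $\deg D>g/100$ for a general member. Then $V$ satisfies assertion (3) of the Main Theorem.
\end{thm}

Set $K:=k(V)$. Let $C_K$ be the generic member of $V$, which is geometrically integral. Let $\Gamma$ be its normalization over $K$, and $\gamma$ the arithmetic genus of $\Gamma$. Then $g\le\gamma\le p_a$, and $\gamma=g$ if $V$ is generically equinormalizable.

\begin{lem}\label{lem:genus}
If $p=0$, then $\dim V\le h^0(X,\CN'_f)$ for a general member. If $p>0$, then
$$\dim V\le h^0(X,\CN'_f)+\frac{2(\gamma-g)}{p-1}.$$
\end{lem}

\begin{proof}
Let $B\subseteq\CM$ be a smooth irreducible locally closed subscheme that maps dominantly to $V$, and $\CX\to B$ the universal curve. The map $B\to V$ is injective on points, so $K':=k(B)$ is a finite purely inseparable extension of $K$. The generic fiber $X'$ of $\CX\to B$ is smooth, and its function field is $k(\CX)=K(\Gamma)\otimes_KK'$.

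The Kodaira--Spencer map $\Der_k(K')\to H^0(X',\CN_f)$ is injective. By \eqref{eq:diff}, the kernel of its composition with the map to $H^0(X',\CN'_f)$ is the kernel of the differential of $B\to|L|$, namely $\mathfrak k:=\Der_K(K')$. Hence
$$\dim V\le h^0(\CN'_f)+\dim_{K'}\mathfrak k.$$
If $p=0$, then $\mathfrak k=0$ and we are done. Assume that $p>0$.

Each $\theta\in\mathfrak k$ extends to the derivation $\tilde\theta:=1\otimes\theta$ of $k(\CX)$, which annihilates $K(\Gamma)$. Let $\CF\subseteq T_\CX$ be the saturated subsheaf of vector fields that annihilate $K(\Gamma)$. It is generically spanned by the $\tilde\theta$. If $\theta_0$ is a regular local lift of $\theta$ to $\CX$, then $\theta_0-\tilde\theta$ is a rational vector field on $X'$, whose polar part does not depend on $\theta_0$. Taking polar parts defines an $\CO_{X'}$-linear map $\sigma$ from $\CO_{X'}\otimes\mathfrak k$ onto a torsion sheaf, of dimension $\ell$ over $K'$, say. The kernel of $\sigma$ is isomorphic to $\CF|_{X'}$, so $\deg\CF|_{X'}=-\ell$.

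The Kodaira--Spencer class of $\theta$ is represented locally by $df(\theta_0)=df(\theta_0-\tilde\theta)$. It therefore vanishes if $\sigma(\theta)=0$. Thus, $\sigma$ is injective on $\mathfrak k$, and $\ell\ge\dim\mathfrak k$.

Let $\pi\colon\CX\to\CX/\CF$ be the quotient by the foliation $\CF$. Set $K'':=K\cdot(K')^p$. The generic fiber of $\CX/\CF$ is the normalization $\Gamma''$ of $\Gamma\otimes_KK''$, whose arithmetic genus $\gamma''$ is at most $\gamma$. The canonical bundle formula for a purely inseparable morphism of height one between normal varieties \cite[Proposition~2.10]{PW22} states that
$$K_\CX\sim\pi^*K_{\CX/\CF}+(p-1)\det\CF .$$
The map $X'\to\Gamma''\otimes_{K''}K'$ is birational. Taking degrees on $X'$, we get $2g-2=2\gamma''-2-(p-1)\ell$. Hence $\dim\mathfrak k\le\ell\le 2(\gamma-g)/(p-1)$.
\end{proof}

We now prove Theorem~\ref{thm:many}.

\subsubsection*{Step 1: The genus of $\Gamma$ is large.}
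We have $\deg\CN'_f\le(2-\frac1{100})g+O(d)$. By the theorems of Clifford and Riemann--Roch, $h^0(\CN'_f)\le(1-\frac1{200})g+O(d)$. On the other hand, $\dim V\ge g+O(d)$ by \eqref{eq:chi}. So Lemma~\ref{lem:genus} implies that $p>0$, and that
\begin{equation}\label{eq:gamma}
\delta\ge\gamma-g\ge\frac{p-1}{500}\,g .
\end{equation}
In particular, $V$ is not generically equinormalizable. It remains to prove that $\delta\ge(p-c_0)g$, where
$$n:=10^5,\qquad c_1:=4800\,n^2(n+1),\qquad c_0:=c_1+2.$$
We may assume that $p>c_0$ and $\delta\le pg$. By \eqref{eq:gamma}, and since $L^2=2p_a+O(d)$,
\begin{equation}\label{eq:sizes}
\gamma\ge pg/500,\qquad pg/300\le L^2=d^2h\le4pg .
\end{equation}

\subsubsection*{Step 2: The differential equation.}
Choose $u_0,u_1,u_2\in H^0(S,H)$ such that $x:=u_1/u_0$ and $y:=u_2/u_0$ form a separating transcendence basis of $k(S)$. Since $\dim V>0$, the curve $\Gamma$ dominates $S$, so $k(S)\subset K(\Gamma)$. After interchanging $x$ and $y$ if necessary, we may assume that $dx\ne0$ in $\Omega_{K(\Gamma)/K}$. We denote the derivation $d/dx$ of $K(\Gamma)$ over $K$ by a prime, and set $\eta:=y'$. On the geometric normalization of $\Gamma$, the function $\eta$ is a ratio of two sections of $\omega(2H)$. Hence its polar divisor $Q$ on $\Gamma$ has degree at most $2g-2+2dh\le3g$.

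Set $b:=\lceil 3ng/dh\rceil$. Then $b$ tends to infinity with $d$, so we may assume that $b\le4ng/dh$ and $b^2h/3\le h^0(S,bH)\le b^2h$. By \eqref{eq:sizes},
\begin{equation}\label{eq:b}
b\le1200\,nd/p<d,\qquad (n+1)\,h^0(S,bH)\le\frac{16n^2(n+1)g^2}{d^2h}\le\frac{c_1g}{p}.
\end{equation}

The divisor $A:=nQ+bH$ on $\Gamma$ is base point free, defines a birational morphism, and has degree at most $2bdh$. We apply Lemma~\ref{lem:cast} to the integral curve $\Gamma\otimes_K\overline K$. Using \eqref{eq:sizes}, we get
$$h^0(\Gamma,A)\le1+\frac{16b^2d^2h^2}{\gamma}\le1+32000\,b^2h<(n+1)\,h^0(S,bH).$$
Therefore there exist $F_0,\dots,F_n\in H^0(S,bH)\otimes_kK$, not all zero, such that the functions $\varphi_i:=F_i/u_0^b$ satisfy
\begin{equation}\label{eq:ode}
\sum_{i=0}^n\varphi_i\,\eta^i=0\quad\text{in }K(\Gamma).
\end{equation}
Choose such a relation of minimal degree in $\eta$. Since $b<d$, no non-zero $F_i$ vanishes on $C_K$, so this degree is positive. It is also less than $p$. By minimality, $\sum i\varphi_i\eta^{i-1}\ne0$.

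\subsubsection*{Step 3: The conclusion.}
Let $\Theta\subseteq\Der_k(K)$ be the $K$-subspace of derivations that annihilate the coordinates of all the $F_i$ in a basis of $H^0(S,bH)$. By \eqref{eq:chi} and \eqref{eq:b},
$$N:=\dim\Theta\ge g-c_1g/p+O(d).$$
Extend $\theta\in\Theta$ to $K(\Gamma)$ by the rule $\theta(x)=0$, and set $v_\theta:=\theta(y)$. The commutator of $\theta$ and $d/dx$ annihilates $K(x)$, and hence is zero. Thus, $\theta(\eta)=v_\theta'$. Applying $\theta$ to \eqref{eq:ode}, we obtain
$$\Big(\sum\frac{\partial\varphi_i}{\partial y}\,\eta^i\Big)v_\theta+\Big(\sum i\varphi_i\eta^{i-1}\Big)v_\theta'=0 .$$
This is a linear equation of first order that does not depend on $\theta$. So the ratio of any two non-zero functions $v_\theta$ has zero derivative.

Let $s\in H^0(S,L)\otimes_kK$ be an equation of $C_K$, scaled so that one of its coordinates is $1$. The other coordinates then generate $K$. For $\theta\ne0$, the section $\theta(s)$, obtained by applying $\theta$ to the coordinates, is non-zero and is not proportional to $s$. Hence the restrictions of the sections $\theta(s)$ form an $N$-dimensional subspace of $H^0(\Gamma,L)$. Applying $\theta$ to the equation $s/u_0^d=0$ in $K(\Gamma)$ gives
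$$\frac{\theta(s)}{u_0^d}=-\frac{\partial(s/u_0^d)}{\partial y}\,v_\theta .$$
Thus, the ratios of the sections in this subspace have zero derivative. On the normalization of $\Gamma\otimes_K\overline K$, which is a smooth curve of genus $g$, they are therefore $p$-th powers.

Taking $p$-th roots, we obtain a line bundle of degree at most $L^2/p$ with at least $N$ independent sections on this curve. By the theorems of Clifford and Riemann--Roch, $L^2/p\ge2\min\{N,g\}-2$. Consequently,
$$\delta=\tfrac12L^2-g+O(d)\ge(p-1-c_1)g+O(d)\ge(p-c_0)g .$$
This proves Theorem~\ref{thm:many}.\qed

\section{The proof of the Main Theorem}\label{sec:proof}
The degree of $D$ is constant on a dense open subset of $V$. If it is at most $g/100$, then (1) or (2) holds by Theorem~\ref{thm:few}. Otherwise, (3) holds by Theorem~\ref{thm:many}. This proves the Main Theorem.\qed

\begin{proof}[Proof of the Corollary]
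Since $\delta\le g$, we have $g\ge p_a/2\ge d^2/5$ for large $d$. By Proposition~\ref{prop:lower}, the Main Theorem with $\varepsilon=1/5$ applies to every irreducible component of $V^\irr_{g,d}$. Case (2) would give $\delta\ge g-cd>\theta g$, and case (3) would give $\delta\ge\frac{p-1}{500}g>\theta g$. Hence (1) holds.
\end{proof}

It remains to show that the exceptional cases occur. Let $\phi\colon Y\to S$ be a finite morphism of degree $m$ from a smooth connected surface, such that $K_Y\sim\phi^*K_S$ and $d\phi\ne0$. For large $j$, a general member $X$ of $|j\phi^*H|$ is smooth, and maps birationally onto a member of $|dH|$, where $d=mj$. The images form an irreducible family $V\subseteq V^\irr_{g,d}$. By adjunction and the Riemann--Roch theorem,
$$2g-2=\frac{L^2}{m}+K_S\cdot L,\qquad\dim V=\dim|L|-\delta+\chi(\CO_Y)-\chi(\CO_S).$$

\begin{ex}\label{ex:etale}
Suppose that $\phi$ is \'etale, $m\ge2$, and $\chi(\CO_S)>0$. Then $\dim V$ exceeds the expected dimension by $(m-1)\chi(\CO_S)$, while $D=0$ and $\delta=(m-1)g+O(d)$. Thus, case (2) cannot be omitted, and its bound on $\delta$ is sharp up to the linear term.
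\end{ex}

\begin{ex}\label{ex:insep}
Suppose that $p>0$, $Y$ is an abelian surface, and $S$ is its quotient by an infinitesimal subgroup scheme of order $p$. Then $V$ has the expected dimension, and $\delta=(p-1)(g-1)$. The differential $d\phi$ has constant image of rank one, so $D$ is a canonical divisor of $X$, of degree $2g-2$. For large $d$, the family satisfies neither (1) nor (2). Thus, case (3) cannot be omitted in any positive characteristic, and its bound on $\delta$ is sharp up to the value of $c_0$.
\end{ex}

\end{document}
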